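\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{NB}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{On locally free actions of $\widetilde{\SL}(2,\R)$ on spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57S20; Secondary 57S25, 57R25, 57R30}

\begin{abstract}
We show that a non-compact simple Lie group can act locally freely on a sphere.
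For every $m\geq1$, the universal covering group of $\SL(2,\R)$ has a $C^\infty$
action on the standard sphere $S^{16m-1}$ all of whose isotropy groups are discrete.
\end{abstract}
\maketitle

\section{Introduction}\noindent
Let $G$ be the universal covering group of $\SL(2,\R)$. A locally free action of
$G$ on a closed manifold amounts to three vector fields $K,P,Q$ that are linearly
independent at every point and satisfy
\begin{equation}\label{brackets}
[K,P]=Q,\qquad [K,Q]=-P,\qquad [P,Q]=-K.
\end{equation}
This note is concerned with the existence of such triples on spheres. If the last
sign is reversed, the Hopf fields on $S^{4k-1}$ are a solution. If all brackets
are required to vanish, one meets Milnor's rank problem, see \cite{Lima}. For
non-compact simple groups, the question belongs to Zimmer's program \cite{Fisher}.
There, theorems of M.~Gromov \cite{Gromov} and R.~Zimmer \cite{Zimmer} force the
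fundamental group to be large when the action preserves a volume and satisfies a
further geometric or dynamical hypothesis. The standard locally free actions of $G$
(on double coset manifolds, or induced from a lattice or a parabolic subgroup) all
live on manifolds with infinite fundamental group. Many actions of non-compact
simple groups on spheres are known, see \cite{Uchida}, \cite{FM}, but they have
isotropy groups of positive dimension. To our knowledge, it has remained open
whether any non-compact simple Lie group acts smoothly and locally freely on any
sphere. We prove that $G$ does so on $S^{15},S^{31},S^{47},\ldots$
(Theorem \ref{main}).

The first part of the proof is topological. We describe $S^{16m-1}$ as the result
of cutting $\partial(N\times D^4)$ along a hypersurface $\partial N\times Y$ and
regluing it by a map $Y\to\Sp(1)$ of degree $\pm1$. Here $N$ is a disc bundle over
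$S^{8m-1}$, and $Y=G/\Gamma$ is a circle bundle over a surface. The description
comes from a quaternionic Milnor fibration \cite[\S11]{Milnor68}; Milnor fibrations
were first used to foliate spheres by H.\,B.~Lawson \cite{Lawson}.

The second part supplies the actions. We give explicit vector fields that switch
off an arbitrary $G$-action in the presence of an auxiliary plane. With their help,
a Brieskorn sphere bounding a contractible manifold yields a locally free action on
$N$. The regluing is then realized by a loop of representations of $\Gamma$ in
$\Diff(\partial N)$ along which the centre of $\Gamma$ makes one full turn. Three
familiar ideas enter these steps: deforming an action of a solvable group to the
trivial one (see \cite{Hirsch}), smoothing an action along a boundary by a flat
change of coordinate (see \cite{Parkhe}), and absorbing the curvature of a bundle
over a surface by commutators, as in Mather--Thurston theory \cite{Thurston},
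\cite{Freedman}. None of the theorems of these last four papers is needed.

\section{General remarks on $G$-actions}\noindent
All manifolds and actions are of class $C^\infty$. The group $G$ acts on the
hyperbolic plane, in which we fix polar coordinates $(r,\theta)$. Let
$k_\theta=\exp(\theta K)$ be the rotations about the origin and $a_r=\exp(rP)$ the
translations along the geodesic $\theta=0$, and put $Q=\Ad(k_{\pi/2})P$. Then
\eqref{brackets} holds in the Lie algebra $\mathfrak g$ of $G$, the centre of $G$
is generated by $k_{2\pi}$, and
\begin{equation}\label{Ad}
\Ad(a_r)K\ =\ \cosh r\, K-\sinh r\, Q .
\end{equation}
With $n_u=\exp u(Q-K)$ we have $a_rn_ua_{-r}=n_{e^ru}$, and
$(x,y,u)\mapsto k_xa_yn_u$ is a diffeomorphism $\R^3\to G$. The fundamental field
of $\xi\in\mathfrak g$ on a $G$-manifold $F$ is denoted by $\xi_F$. Conversely,
every anti-homomorphism from $\mathfrak g$ to vector fields whose values are
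complete comes from a $G$-action \cite{Palais}. An action is locally free wherever
it maps equivariantly to a locally free one.

A $G$-manifold $M$ with boundary is always required to have a collar
$\partial M\times[0,1)$ on which $G$ acts through the first factor. The flow of an
invariant vector field transverse to $\partial M$ provides one. Such manifolds can
be glued along equivariant diffeomorphisms of boundary components.

We shall use two cocompact lattices of $G$. The first is given by the following
result.

\begin{thm}[\cite{Milnor75}, \cite{AK}]\label{brieskorn}
The Brieskorn sphere $X=\Sigma(2,5,7)$ is diffeomorphic to the quotient of $G$ by a
discrete subgroup, and it bounds a compact contractible smooth $4$-manifold $C$.
\end{thm}

For the second, take a closed hyperbolic surface $\Sigma$ of genus $d$ and lift
standard generators of its Fuchsian group to elements $\alpha_i,\beta_i\in G$. By
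\cite{Milnor58},
\[
\prod_{i=1}^d[\alpha_i,\beta_i]\ =\ \zeta\ :=\ k_{\pm4\pi(d-1)},
\qquad\text{where }[a,b]=aba^{-1}b^{-1}.
\]
The lifts generate a lattice $\Gamma$, which is presented by this relation and the
condition that $\zeta$ be central. Hence $Y:=G/\Gamma$ is the circle bundle of
Euler number $\pm1$ over $\Sigma$, with fibre class $\zeta$. For any
$\Gamma$-manifold $F$, the \emph{suspension} $G\times_\Gamma F$ maps equivariantly
to $Y$ and is therefore a locally free $G$-manifold. If the action on $F$ extends
to $G$, then $[g,v]\mapsto(gv,g\Gamma)$ identifies the suspension with the diagonal
action on $F\times Y$.

Finally, consider a bundle over $Y\times[0,1]$ with closed fibre $V$, trivialized
over both ends. Extending the first trivialization and comparing it with the second
gives a \emph{transition map} $Y\to\Diff(V)$. Its homotopy class determines the
bundle up to isomorphisms that respect the two trivializations.

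\section{Topological conditions and a decomposition of the sphere}\noindent
A sphere $S^n$ has three independent vector fields only if $n\equiv3\bmod4$
\cite{SW}. Moreover, $G$ cannot act locally freely on $S^3$, since the action would
be transitive and $G$ is contractible. Our main result is the following.

\begin{thm}\label{main}
For every $m\geq1$, the group $G$ acts smoothly and locally freely on the standard
sphere $S^{16m-1}$.
\end{thm}

The proof will be completed in Section \ref{sphere}. We begin with two topological
lemmas. Choose anticommuting orthogonal complex structures $J_1,\ldots,J_7$ on
$\R^8=\HH^2$, and put $J_0=\Id$. Any two pairs of anticommuting orthogonal complex
structures are conjugate, so we may assume that $J_1u=u\qi$ and $J_2u=u\qj$. Let
the $J_a$ act diagonally on $\R^{8m}=\HH^{2m}$. We denote by $E\to S^{8m-1}$ the
vector bundle with fibres
\[
E_u\ =\ \{J_0u,J_1u,\ldots,J_7u\}^\perp ,
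\]
by $N$ the disc bundle of $E\oplus\R^5$, and by $V$ the boundary of $N$.

\begin{lem}\label{link}
There is an action of $\Sp(1)=S^3$ on $V$ with the following properties.
\begin{enumerate}
\item For either sign, gluing $N\times S^3$ to $V\times D^4$ by
$(v,q)\mapsto(q^{\pm1}v,q)$ gives the standard sphere $S^{16m-1}$.
\item There are equivariant diffeomorphisms $h_1,\ldots,h_s$ of $V$, equivariantly
isotopic to the identity, and invariant functions $f_1,\ldots,f_s$ such that
\begin{equation}\label{coboundary}
\sum_{i=1}^s\,(f_i\circ h_i^{-1}-f_i)\ =\ 1 .
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Write $\langle x,y\rangle=\sum\bar x_iy_i$ on $\HH^{2m}$. On the unit sphere of
$\HH^{2m}\oplus\HH^{2m}$, consider the action $q(x,y)=(x,y\bar q)$ and the function
$f(x,y)=\langle y,x\rangle$. Then $f(q(x,y))=qf(x,y)$, and $0$ is a regular value
of $f$. For small $c>0$, put $N'=f^{-1}[c,\infty)$. Radial parallel transport for
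an invariant connection identifies $\{|f|\leq c\}$ equivariantly with
$f^{-1}(0)\times D^4$, so that $f/c$ becomes the projection and $\partial N'$
becomes $f^{-1}(0)\times\{1\}$. The map $(p,q)\mapsto qp$ identifies $N'\times S^3$
with $\{|f|\geq c\}$. Thus the sphere is obtained by the gluing
$(v,q)\mapsto(qv,q)$. Quaternionic conjugation on the factors $S^3$ and $D^4$
changes the sign of the exponent.

It remains to identify $N'$ with $N$. For $u=x+y$ and $u'=x-y$ we have
\[
|u|^2+|u'|^2=2,\qquad |u|^2-|u'|^2=4\,\mathrm{Re}\,f,\qquad
\mathrm{Im}\,\langle u,u'\rangle=2\,\mathrm{Im}\,f .
\]
Hence $(u/|u|,u')$ maps $N'$ diffeomorphically onto a disc bundle of the vector
bundle $\{u\qi,u\qj,u\qk\}^\perp$ over $S^{8m-1}$. Exchanging the trivial summands
$\R u$ and $\R u\qk$, we see that this bundle is isomorphic to
$\{u,J_1u,J_2u\}^\perp\cong E\oplus\R^5$. This proves (1), with $V\cong f^{-1}(0)$.

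The group $\Sp(2m)$ acts on $f^{-1}(0)$ and commutes with $\Sp(1)$. At every point,
some element of its Lie algebra moves the vector $x$ or the matrix $yy^*$, because
$2m\geq2$. The entries of $x$ and $yy^*$ are $\Sp(1)$-invariant. By compactness, we
find an invariant partition of unity $\chi_1,\ldots,\chi_s$, invariant vector
fields $Z_i$ and invariant functions $f'_i$ with $Z_if'_i=1$ near the support of
$\chi_i$. Let $h_i^{-1}$ move each point $v$ along $Z_i$ for the time $c\chi_i(v)$.
For small $c>0$ this is an equivariant diffeomorphism, letting $c$ tend to zero
gives the isotopy, and $f'_i\circ h_i^{-1}-f'_i=c\chi_i$. Put $f_i=f_i'/c$.
\end{proof}

From now on, the genus of $\Sigma$ is a fixed number $d\geq\max(4,s+1)$.

\begin{lem}\label{reglue}
The manifold $Y$ embeds in the interior of $D^4$. If
$(N\times S^3)\cup_{\Id}(V\times D^4)$ is cut along $V\times Y$ and reglued by
$(v,y)\mapsto(\Phi(y)v,y)$, where $\Phi:Y\to\Sp(1)$ has degree $\pm1$, then the
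result is diffeomorphic to $S^{16m-1}$.
\end{lem}

\begin{proof}
Let $\Sigma_0$ be $\Sigma$ minus an open disc. We obtain $Y$ from the Hopf
fibration of $S^3$ on replacing a fibred solid torus $D^2\times S^1$ by
$\Sigma_0\times S^1$. Embed $\Sigma_0$ in $D^2\times(-1,1)$ so that it agrees with
$D^2\times\{0\}$ near the boundary. This embeds $Y$ in $S^3\times(-1,1)$, hence in
the interior of $D^4$.

The regluing turns $V\times D^4$ into the $V$-bundle associated with a principal
$\Sp(1)$-bundle over $D^4$ that is trivialized over $S^3$. The obstruction in
$H^4(D^4,S^3;\mathbb Z)$ to extending this trivialization is $\pm\deg\Phi$. So the
given trivialization differs from a global one by a map homotopic to
$q\mapsto q^{\pm1}$, and Lemma \ref{link} applies.
\end{proof}

\section{The building blocks and their actions}

\subsection{The plane $B$}
Put $P_\theta=\Ad(k_\theta)P$ and $Q_\theta=\Ad(k_\theta)Q$, and write
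$\xi\in\mathfrak g$ as
\[
\xi\ =\ \xi_0K+\xi_1P_\theta+\xi_2Q_\theta .
\]
Here $\xi_0$ is constant, while $\xi_1,\xi_2$ are linear in
$(\cos\theta,\sin\theta)$. The element $\Ad(k_\theta a_r)K$ vanishes at the point
$(r,\theta)$ of the hyperbolic plane. By \eqref{Ad}, the fundamental field of $\xi$
is therefore
\begin{equation}\label{plane}
\xi_B\ =\ \xi_1\,\partial_r+(\xi_0+\xi_2\coth r)\,\partial_\theta .
\end{equation}
We define two smooth functions on $\R$, both zero for $t\leq0$, by
\[
\omega(t)=\exp(-e^{1/t}),\qquad \eta(t)=\omega(t)/\omega'(t)=t^2e^{-1/t}
\qquad(t>0).
\]
Identify the hyperbolic plane with the open unit disc in $B:=\mathbb C$ by
$w=|w|e^{i\theta}$, where $|w|=r$ for small $r$ and
\[
\eps\ :=\ 1/\sinh r\ =\ \omega(1-|w|)\qquad\text{for large }r .
\]
Set $\eps=0$ for $|w|\geq1$. Near the unit circle we have
\[
\coth r=\sqrt{1+\eps^2},\qquad
\partial_r=\sqrt{1+\eps^2}\;\eta(1-|w|)\,\partial_{|w|},
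\]
and these formulas extend \eqref{plane} smoothly to $B$. We obtain a $G$-action on
$B$ in which every circle of radius $\geq1$ is a copy of the circle at infinity.
The element $k_\theta$ acts by $w\mapsto e^{i\theta}w$, so the centre acts
trivially.

By an \emph{action over $B$} on a manifold $A$ we mean a $G$-action on $B\times A$
of the form
\[
g(w,p)\ =\ (gw,\,c(g,w)p),
\]
where $c(g,w)\in\Diff(A)$ does not depend on $|w|$ for $|w|\geq1$. Actions over $B$
on $A$ and $A'$ give one on $A\times A'$. If $M$ is a $G$-manifold with an
equivariant map $w:M\to B$, then $g(x,p)=(gx,c(g,w(x))p)$ is a $G$-action on
$M\times A$, called the \emph{pull-back}.

\begin{prop}[Switching off an action]\label{switch}
For every closed $G$-manifold $F$, there is an action over $B$ on $\R\times F$ such
that
\[
c(g,w)(t,y)=(t,y)\ \text{ for }t\leq-1,\qquad
c(g,w)(t,y)=(t,gy)\ \text{ for }t\geq1 .
\]
\end{prop}

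\begin{proof}
Choose smooth functions $\mu,b,\kappa$ of $t$ as follows. For $t\leq1/2$, let
$\mu=\omega$ and $b=-\eta$. For $t\geq1$, let $\mu=1$ and $b=0$, and let $\mu$ be
positive in between. Let $\kappa=0$ for $t\leq-1$ and $\kappa=1$ for $t\geq-1/2$.
Put
\[
\nu\ =\ \sqrt{1+\eps^2}-\sqrt{\mu^2+\eps^2},\qquad
\lambda\ =\ \frac{\mu\coth r+b\mu'\tanh r}{\sqrt{\mu^2+\eps^2}} .
\]
For $t\leq1/2$ we have $b\mu'=-\mu$, and thus
\begin{equation}\label{lambda}
\lambda\ =\ \frac{1}{\sqrt{1+\eps^2}}\cdot\frac{\mu\,\eps^2}{\sqrt{\mu^2+\eps^2}} ;
\end{equation}
we set $\lambda=0$ where $\mu=\eps=0$. On $B\times\R\times F$, consider the vector
fields
\begin{equation}\label{fields}
\xi^\sharp\ =\ \xi_B+\xi_1\,b\tanh r\;\partial_t
+\kappa\,\big((\xi_0+\nu\xi_2)K+\lambda\xi_1P_\theta+\mu\xi_2Q_\theta\big)_F .
\end{equation}
They equal $\xi_B$ for $t\leq-1$. For $t\geq1$ we have $\lambda=\mu=1$ and $\nu=0$,
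so they equal $\xi_B+\xi_F$.

We first check smoothness, which is in question only at $w=0$ and where
$\mu=\eps=0$. Near $w=0$,
\[
\nu=\frac{\cosh r-\sqrt{1+\mu^2\sinh^2r}}{\sinh r},\qquad
\lambda=\frac{\mu\cosh r+b\mu'\tanh r\sinh r}{\sqrt{1+\mu^2\sinh^2r}} .
\]
Hence $\nu/r$, $(\tanh r)/r$ and $(\lambda-\mu)/r^2$ are smooth functions of
$(r^2,t)$. Moreover, $r\xi_1$, $r\xi_2$ and $rP_\theta$ are linear in $w$, and
\[
\lambda\xi_1P_\theta+\mu\xi_2Q_\theta\ =\ \mu(\xi-\xi_0K)+(\lambda-\mu)\xi_1P_\theta .
\]
So $\xi^\sharp$ is smooth there. Near a point with $\mu=\eps=0$, by \eqref{lambda},
we have to consider functions $H(\omega(t),\omega(1-|w|))$, where $H$ is smooth on
$\R^2\setminus\{0\}$ and positively homogeneous of degree $1$ or $2$. For every
integer $j\geq1$, the function $\omega^{1/j}$ is smooth, and
$(x,y)\mapsto H(x^j,y^j)$ is of class $C^{j-1}$ by homogeneity. The functions in
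question are therefore of class $C^{j-1}$ for all $j$.

Next we verify the bracket relations, at first with $\kappa$ replaced by $1$ and on
the set $0<|w|<1$. Define $\delta(r,t)$ by $\sinh\delta=\mu\sinh r$, and put
$D=\partial_r+b\tanh r\,\partial_t$. Then
\[
\lambda=D\delta,\qquad \nu=(\cosh r-\cosh\delta)/\sinh r .
\]
Let $\varphi_\tau$ be the flow of $b\,\partial_t$. We transport the action
$g(w,t_0,x)=(gw,t_0,gx)$ by the diffeomorphism $(w,t_0,x)\mapsto(w,t,y)$ given by
\[
t=\varphi_{\log\cosh r}(t_0),\qquad y=\exp\big((\delta(r,t)-r)P_\theta\big)\,x .
\]
This map commutes with the rotations. Hence $K$ becomes $\partial_\theta+K_F$, and
it suffices to compute the other fields at $\theta=0$. There, $P$ becomes
\[
D+(D\delta-1)P_F+P_F\ =\ D+\lambda P_F .
\]
The element $\Ad(a_r)K$ does not move $w$ or $t$, and it moves $y$ by
$\Ad(a_\delta)K$. By \eqref{Ad}, the element $Q=\coth r\,K-\Ad(a_r)K/\sinh r$
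becomes
\[
\coth r\,(\partial_\theta+K_F)-\frac{\cosh\delta\,K_F-\sinh\delta\,Q_F}{\sinh r}
\ =\ \coth r\,\partial_\theta+\nu K_F+\mu Q_F .
\]
These are the fields \eqref{fields}, which therefore satisfy the bracket relations.
For $t\leq0$ they have the form $\xi_B+j(\xi)K_F$ with functions $j(\xi)$ on $B$.
The $F$-component of the bracket of two such fields is linear in $j$, so the
relations persist when $j$ is multiplied by $\kappa(t)$.

By continuity, the relations hold for $|w|\leq1$. For $|w|\geq1$, the fields are
tangent to the levels of $|w|$ and independent of $|w|$, so the relations hold
there as well. Finally, the fields are complete, since they preserve the compact
sets $\{|w|\leq R,\ |t|\leq R\}$ for $R\geq1$.
\end{proof}

\subsection{The disc bundle $N$}
Fix a smooth unbounded function $\psi$ on $\R$ with $\psi=0$ on $(-\infty,2]$ and
$\psi'>0$ on $(2,\infty)$.

\begin{lem}\label{eight}
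There is an action over $B$ on $\R^8$ with the following properties.
\begin{enumerate}
\item $c(g,w)p=p$ for $|p|\leq1$.
\item The set $\{|p|\geq2\}=S^7\times[2,\infty)$ is invariant, and $c(g,w)$ acts on
it through the first factor.
\item The action is locally free at all points $(w,p)$ with $|p|\geq2$.
\end{enumerate}
\end{lem}

\begin{proof}
With $X$ and $C$ as in Theorem \ref{brieskorn}, put $C'=C\cup([-1,\infty)\times X)$.
Proposition \ref{switch}, applied to $F=X$, gives an action over $B$ on $C'$ that
is trivial on $C$. Take the product action on $C'\times C'$. The function
$f=\psi(t_1)+\psi(t_2)$, where $\psi(t_i)$ is extended by zero over $C$, is proper
and invariant. The vector field
$Z=\psi(t_1)\partial_{t_1}+\psi(t_2)\partial_{t_2}$ is invariant as well, and
$Zf>0$ where $f>0$. So the flow of $Z/Zf$ identifies $\{f\geq1\}$ equivariantly
with $\{f=1\}\times[1,\infty)$. Each invariant set $\{t_i>2\}$ maps equivariantly
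to $X$, whence the action is locally free where $f>0$.

The compact manifold $W=\{f\leq1\}$ is a deformation retract of $C'\times C'$, so
it is contractible. Its boundary is covered by the two open sets $\{t_i>2\}$. Each
has the homotopy type of $X$, their intersection has that of $X\times X$, and the
inclusions correspond to the two projections. By van Kampen's theorem, $\partial W$
is simply connected. Choose an $8$-disc in the interior of $C\times C$. By the
$h$-cobordism theorem \cite{Smale}, the closure of its complement in $W$ is
diffeomorphic to $S^7\times[1,2]$. This gives the required diffeomorphism
$C'\times C'\cong\R^8$.
\end{proof}

Write $\R^5=B\oplus\R^3$. We realize $N$ as the fibrewise star-shaped subset
\begin{equation}\label{N}
|y|^2+\psi(|w|)+|z|^2\ \leq\ 1,\qquad (y,w,z)\in E\oplus B\oplus\R^3 .
\end{equation}
Let $\rho_0$ be the action of $G$ on $V=\partial N$ that moves only the coordinate
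$w$.

\begin{prop}[Properties of $N$]\label{disc}
There is a locally free $G$-action on $N$ for which $w:N\to B$ is equivariant. If
$\rho$ denotes its restriction to $V$, then there is a $G$-action on $V\times[0,1]$
which is $\rho$ at one end and $\rho_0$ at the other.
\end{prop}

\begin{proof}
For $p\in\R^8\setminus\{0\}$, let $A(p)$ be the orthogonal matrix with rows
$J_ap/|p|$, $a=0,\ldots,7$. We lift the action of Lemma \ref{eight} to an action
over $B$ on $\R^8\times\R^8$ by
\[
(p,y)\ \longmapsto\ \big(p',\,A(p')^{-1}A(p)\,y\big),\qquad p'=c(g,w)p .
\]
This is the identity for $0<|p|\leq1$, so it extends smoothly over $p=0$. Take the
product of $m$ copies, with coordinates $p=(p_1,\ldots,p_m)$ and
$y=(y_1,\ldots,y_m)$. Let $\chi$ be a positive smooth function on $(0,\infty)$ with
$\chi(t)=t$ for $t\leq1/2$ and $\chi(t)=1$ for $t\geq1$. Then $|y|^2$ and
\[
\ell(p,y)\ =\ \sum_{i=1}^m\chi(|p_i|)\,A(p_i)\,y_i\ \in\ \R^8
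\]
are smooth and invariant, and $\ell(p,\cdot)$ is onto for $p\neq0$. Its kernels
form an invariant Euclidean vector bundle $\hat E$ over $\R^{8m}\setminus\{0\}$. On
the sphere $S_0=\{|p|=1/2\}$, the components of $\ell(p,y)$ are the scalar products
of $y$ with the vectors $J_ap$. Thus $\hat E|_{S_0}=E$, and all $c(g,w)$ are the
identity on $\hat E$ near $S_0$.

The hypersurface $S=\{\sum\psi(|p_i|)=1\}$ is invariant and meets every ray from
the origin once and transversally. So $S_0$ and $S$ bound an invariant region
$\Omega\cong S^{8m-1}\times[0,1]$, and $\hat E|_\Omega\cong E\times[0,1]$. Using
this product structure, we identify $N$ with the subset \eqref{N} of
$\hat E|_S\oplus B\oplus\R^3$, where $G$ acts trivially on $\R^3$. This subset is
invariant. The action on it is locally free, because at every point of $S$ some
$|p_i|$ exceeds $2$. The subset of $\hat E|_\Omega\oplus B\oplus\R^3$ defined by
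equality in \eqref{N} is the required $G$-manifold $V\times[0,1]$.

The collars are provided by the invariant vector fields
$y\,\partial_y+\psi(|w|)\partial_{|w|}+z\,\partial_z$ along $\partial N$ and
$\sum\psi(|p_i|)\partial_{|p_i|}$ over $S$. Near $S_0$ only $w$ moves, so a collar
exists there too.
\end{proof}

\subsection{The twisted cylinder $V\times Y\times[0,1]$}
We now work with actions of $\Gamma$, whose suspensions are automatically locally
free. The first step removes what is left of the action on $V$.

\begin{lem}\label{drift}
There is an action of $\Gamma$ on $V\times\R$ that covers an action on $\R$,
equals $\rho_0\times\Id$ for $t\leq-1$, and is trivial for $t\geq5$.
\end{lem}

\begin{proof}
Elements of $G$ act on $V$ by $\rho_0$; in particular, central elements act
trivially. We let $\zeta$ act trivially on $V\times\R$. Choose smooth paths
$\alpha_i(t)$, $i\leq d$, and $\beta_i(t)$, $i<d$, in $G$ that equal
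$\alpha_i,\beta_i$ for $t\leq0$ and $1$ for $t\geq1$. Put
$\pi(t)=\prod_{i<d}[\alpha_i(t),\beta_i(t)]$, and choose a smooth path with
\[
\beta_d(t)=\zeta^{-1}\pi(t)\,\alpha_d\beta_d\alpha_d^{-1}\ \text{ for }t\leq2,
\qquad \beta_d(t)=1\ \text{ for }t\geq3 .
\]
By the relation in $\Gamma$, we have $\beta_d(t)=\beta_d$ for $t\leq0$. Let $T$ be
a diffeomorphism of $\R$ supported in $[-1,4]$ with $T(0)=2$. Provisionally, assign
to $\alpha_d$ the map $(v,t)\mapsto(\alpha_d(t)v,T(t))$, and to each of the other
generators $\gamma$ the map $(v,t)\mapsto(\gamma(t)v,t)$. The product of the $d$
commutators is $(v,t)\mapsto(e(t)v,t)$, where
\[
e(t)\ =\ \pi(t)\,\alpha_d(t')\beta_d(t')\alpha_d(t')^{-1}\beta_d(t)^{-1},
\qquad t'=T^{-1}(t).
\]
For $t\leq2$ we have $t'\leq0$ and hence $e(t)=\zeta$. For $t\geq4$ we have
$e(t)=1$. So the relation fails only for $2\leq t\leq4$, where the first $d-1$
pairs of generators act trivially. We use three of these pairs to correct it.

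Let $\sigma$ be the diffeomorphism of $V$ that replaces $w$ by $\bar w$ and $z_1$
by $-z_1$. Under radial projection to the unit sphere bundle of $E\oplus\R^5$ it
becomes an element of $\SO(5)$, so it is isotopic to the identity. Also
$\sigma k_\theta\sigma^{-1}=k_{-\theta}$ on $V$. Writing
$e(t)^{-1}=k_{x(t)}a_{y(t)}n_{u(t)}$, we obtain in $\Diff(V)$
\[
e(t)^{-1}\ =\ [k_{x(t)/2},\sigma]\cdot[a_{y(t)/2},k_\pi]\cdot[n_{-u(t)},a_{\log2}] .
\]
Outside $[2,4]$ we have $y=u=0$ and $x\in4\pi\mathbb Z$, so the first entries of
these commutators are the identity there. Replace the second entries by smooth
paths in $\Diff(V)$ that have the given values on $[2,4]$ and are the identity
outside $[1,5]$. The formula remains true. On $V\times[1,5]$, redefine the maps
assigned to $(\alpha_i,\beta_i)$, $i=1,2,3$, by these three pairs of paths. Then
the product of all commutators is the identity.
\end{proof}

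\begin{prop}[Realization of the twist]\label{twist}
There is a level preserving action of $\Gamma$ on $V\times[0,1]$, trivial near both
ends, whose suspension has a transition map homotopic to a map $Y\to\Sp(1)$ of
degree $\pm1$.
\end{prop}

\begin{proof}
We use the $\Sp(1)$-action and the data $h_i,f_i$ of Lemma \ref{link}. An invariant
function $f$ defines a diffeomorphism $e^{\qi f}:v\mapsto e^{\qi f(v)}v$. These
diffeomorphisms commute with one another, and for every equivariant diffeomorphism
$h$,
\[
[h,e^{\qi f}]\ =\ e^{\qi(f\circ h^{-1}-f)} .
\]
Thus \eqref{coboundary} gives
$\prod_{i\leq s}[h_i,e^{\qi\vartheta f_i}]=e^{\qi\vartheta}$ for $\vartheta\in\R$.

We describe a loop of representations $\Gamma\to\Diff(V)$, starting at the trivial
one. Let $A_i,B_i,Z$ denote the images of $\alpha_i,\beta_i,\zeta$. In each step,
the images that are not mentioned stay fixed.
\begin{enumerate}
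\item Move $A_i$ from $\Id$ to $h_i$, $i\leq s$, along an equivariant isotopy
$h_i^\tau$, $0\leq\tau\leq1$.
\item Put $B_i=e^{\qi\vartheta f_i}$, $i\leq s$, and $Z=e^{\qi\vartheta}$, where
$\vartheta$ increases from $0$ to $2\pi$. From now on, $Z=\Id$.
\item Move $A_d$ from $1$ to $\qj$ in $\Sp(1)$.
\item Put $B_i=e^{\qi\vartheta f_i}$, $i\leq s$, and
$B_d=e^{\qi(\vartheta-2\pi)/2}$, where $\vartheta$ decreases from $2\pi$ to $0$. At
the end, $B_d=-1$.
\item Move first $A_d$ and then $B_d$ to $1$ in $\Sp(1)$, and reverse step (1).
\end{enumerate}
The relations of $\Gamma$ hold throughout. In step (2), $Z$ commutes with all
$A_i,B_i$; in step (4), $[A_d,B_d]=e^{-\qi\vartheta}$. We parametrize the loop
smoothly, so that it is constant near the ends. It defines the desired action on
$V\times[0,1]$.

To compute the transition map, we deform the suspension through bundles that need
not be flat. Write $Y=(\Sigma_0\times S^1)\cup(D^2\times S^1)$, compatibly with the
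projection to $\Sigma$, where the meridian $\partial D^2$ represents
$\prod[\alpha_i,\beta_i]\,\zeta^{-1}$. Suppose that diffeomorphisms $A_i,B_i$ are
given, together with a diffeomorphism $Z$ commuting with them, and put
$R=\prod[A_i,B_i]\,Z^{-1}$. They define a flat bundle over $\Sigma_0\times S^1$,
and $Z$ alone defines one over $D^2\times S^1$. Along meridian and fibre of the
common torus, these bundles have the holonomies $(R,Z)$ and $(\Id,Z)$. A path from
$\Id$ to $R$ in the centralizer of $Z$ therefore glues them to a $V$-bundle over
$Y$. This construction works in families. If $R=\Id$ and the path is constant, it
gives the suspension. If $Z=\Id$, it gives a bundle pulled back from $\Sigma$.

For $0\leq c\leq1$, replace $h_i^\tau$ by $h_i^{c\tau}$ and $f_i$ by $cf_i$ in the
five steps. We agree that $\vartheta=0$ in steps (1) and (5), and $\vartheta=2\pi$
in step (3). Then, along the whole loop,
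\[
R=e^{\qi\vartheta F_c},\qquad
F_c\ =\ c\sum_{i\leq s}\big(f_i\circ(h_i^c)^{-1}-f_i\big)-1 .
\]
We glue by the path $e^{\qi\tau\vartheta F_c}$, $0\leq\tau\leq1$, which commutes
with $Z$. The result is a family of bundles over $Y\times[0,1]$, all trivialized at
both ends, so their transition maps are homotopic. Since $F_1=0$, the bundle for
$c=1$ is our suspension.

For $c=0$, all data lie in $\Sp(1)$, and $F_0=-1$. Up to the end of step (2), they
even lie in $\U(1)$. At that moment we have the pull-back of the principal
$\U(1)$-bundle $L\to\Sigma$ with clutching function $e^{-2\pi\qi\tau}$, whose Euler
number is $\pm1$. The first two steps thus trivialize the pull-back of $L$ to $Y$,
that is, they give a map $Y\to L$ over $\Sigma$. Both circle bundles have Euler
number $\pm1$, so this map has degree $\pm1$ on the fibres, and hence degree
$\pm1$.

In the remaining steps $Z=\Id$. They trivialize $L\times_{\U(1)}\Sp(1)$ over
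$\Sigma$, that is, they give a $\U(1)$-equivariant map $L\to\Sp(1)$. It covers a
map $\Sigma\to S^2$ that pulls the Hopf bundle back to $L$, so its degree is $\pm1$
as well. Up to inversion in $\Sp(1)$, the transition map for $c=0$ is the composite
$Y\to L\to\Sp(1)$.
\end{proof}

\subsection{The sphere $S^{16m-1}$}\label{sphere}
Denote the action of $G$ on $Y=G/\Gamma$ by $\iota$, and trivial actions by $1$.

\begin{proof}[Proof of Theorem \ref{main}]
We have three $G$-manifolds, each of them a $V$-bundle over the product of $Y$ with
a compact interval, and each with two boundary components $V\times Y$.
\begin{enumerate}
\item Apply Proposition \ref{switch} to $F=Y$, restrict to $|t|\leq2$, and pull
back by the equivariant map $w:(V,\rho)\to B$. The actions at the ends are
$\rho\times1$ and $\rho\times\iota$.
\item Take the product of $(Y,\iota)$ with the action on $V\times[0,1]$ from
Proposition \ref{disc}. The actions at the ends are $\rho\times\iota$ and
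$\rho_0\times\iota$.
\item Suspend the action of Lemma \ref{drift} on $V\times[-2,6]$. This is a
$V$-bundle over $G\times_\Gamma[-2,6]$, which is an oriented, hence trivial,
interval bundle over $Y$. The actions at the ends are $\rho_0\times\iota$ and
$1\times\iota$.
\end{enumerate}
All three are locally free, since the first maps equivariantly to $(V,\rho)$ and
the other two to $(Y,\iota)$. Glue them to a $G$-manifold $U$, and let
$\Psi:Y\to\Diff(V)$ be its transition map. Over the base point $y_0=1\Gamma$ of
$Y$, each piece is the product of $V$ with an interval, and all identifications are
the identity. After a homotopy, we may therefore assume that $\Psi=\Id$ on a ball
around $y_0$.

Attach a copy of $U$, along its end $1\times\iota$, to each end of the suspension
in Proposition \ref{twist}. We obtain a locally free $G$-manifold $U'$ with the
action $\rho\times1$ at both ends. Its transition map is homotopic to the pointwise
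product $\Psi^{-1}\Phi\Psi$, where $\Phi:Y\to\Sp(1)$ has degree $\pm1$. By Hopf's
degree theorem, we may take $\Phi=1$ outside the ball just chosen. Then
$\Psi^{-1}\Phi\Psi=\Phi$.

Now let $G$ act on $(N\times S^3)\cup_{\Id}(V\times D^4)$ by Proposition
\ref{disc} on $N$ and $V$, and trivially on $S^3$ and $D^4$. This action is locally
free. The hypersurface $V\times Y$ has an invariant product neighbourhood and
carries the action $\rho\times1$. Cut along it and insert $U'$. The result is a
closed manifold with a smooth locally free $G$-action. It is diffeomorphic to the
manifold obtained by regluing with $\Phi$, which is $S^{16m-1}$ by Lemma
\ref{reglue}.
\end{proof}

\begin{NB}
The actions just constructed are faithful, because $\zeta$ has infinite order in
step (2) of Proposition \ref{twist} when $\vartheta/\pi$ is irrational. In
particular, they do not descend to $\SL(2,\R)$. They preserve no volume form, since
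\eqref{coboundary} shows that $h_1,\ldots,h_s$ have no common invariant probability
measure. We do not know whether a sphere admits a smooth locally free action of
$\SL(2,\R)$ itself, or a volume preserving one of $G$.
\end{NB}

\begin{NB}
The congruence $n\equiv15\bmod16$ comes from the need to split the plane $B$ off
the fibres of $N$, for which we used the seven Clifford vector fields on
$S^{8m-1}$. The other dimensions $n\equiv3\bmod4$, $n\geq7$, remain undecided.
\end{NB}

\end{document}
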